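\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}
\usepackage[top=1in,left=1.3in,right=1.3in,bottom=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fn}{\mathbb{F}_n}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\vphi}{\varphi}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Automorphism groups of free groups have locally uniform exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

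\begin{document}

\begin{abstract}
We prove that for each $n$ there is an $N$ such that every subset of $\Out(\Fn)$ either generates a virtually abelian group or yields two words of length at most $N$ that freely generate a free semigroup. Hence $\Out(\Fn)$ and $\Aut(\Fn)$ have locally uniform exponential growth, which settles a problem left open by Kropholler, Lyman and Ng. The two words can be chosen to generate a free group except in one situation, which does not arise for polynomially growing subgroups. We deduce a quantitative subgroup alternative for the automorphism group of any residually free hyperbolic group, with no hypothesis on the number of ends.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quantitative subgroup alternatives}

Given a subset $S$ of a group, call an element \emph{$N$-short} if it is a product of at most $N$ elements of $S^{\pm1}$. Kropholler, Lyman and Ng \cite{KLN} introduced the following two effective forms of the Tits alternative.

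\begin{defn}
A group satisfies the \emph{quantitative free subgroup--law alternative} if there are an integer $N$ and a nontrivial law such that, for each finite subset $S$, either $\gen S$ obeys the law or two $N$-short elements freely generate a free group. It satisfies the \emph{quantitative UEG--law alternative} if the same holds with the second possibility replaced by a positive lower bound, independent of $S$, on the exponential growth rate of $\gen S$ with respect to $S$.
\end{defn}

The main theorem of \cite{KLN} gives such an alternative for $\Aut(K)$ when $K$ is a one-ended toral relatively hyperbolic group, or a right-angled Artin group whose graph has no separating intersection of links. Both hypotheses exclude the free groups $\Fn$ with $n\ge3$, and that case is posed as an open problem in \cite[Question~1.3 and Remark~4.2]{KLN}. Our main result treats it.

\begin{theorem}\label{thm:main}
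For every $n$ there is $N=N(n)$ with the following property. If $S\subset\Out(\Fn)$ generates a subgroup that is not virtually abelian, then two $N$-short elements freely generate a free semigroup.
\end{theorem}

In most cases we find a free group. Write $\IA_n$ for the kernel of $\Out(\Fn)\to\GL(n,\Z/3)$.

\begin{theorem}\label{thm:free}
In Theorem~\ref{thm:main} the two elements can be chosen to freely generate a free group, unless $\gen S\cap\IA_n$ preserves the conjugacy class of a free factor $A\le\Fn$ and contains an element whose restriction to $A$ has an attracting lamination filling $A$. (Here $A=\Fn$ is allowed.) In particular, they can be so chosen whenever $\gen S$ consists of polynomially growing elements.
\end{theorem}

Theorem~\ref{thm:main} also lets us drop the hypotheses of \cite{KLN} for other groups.

\begin{theorem}\label{thm:applications}
The quantitative UEG--law alternative holds for $\Aut(K)$ and $\Out(K)$ whenever $K$ is a residually free hyperbolic group, with any number of ends. It also holds for $\Out(A_\Delta)$ whenever $A_\Delta$ is the right-angled Artin group of a finite connected triangle-free graph $\Delta$.
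\end{theorem}

We do not completely answer \cite[Question~1.3]{KLN}, which asks for short free \emph{groups} in all cases. In the exceptional case of Theorem~\ref{thm:free} we obtain two short independent loxodromic isometries of a free splitting complex, but we have no control on the overlap of their axes. Our proof would give the full statement if the next question had a positive answer.

\begin{question}
Let $\vphi,\psi\in\Out(\Fn)$ be conjugate, independent, loxodromic isometries of the free splitting complex. Is the coarse overlap of their axes at most a constant, depending only on $n$, times their translation length?
\end{question}

\subsection{Locally uniform exponential growth}

A group has \emph{locally uniform exponential growth} if one constant $c>0$ bounds from below the exponential growth rate of each finitely generated subgroup of exponential growth, for each of its finite generating sets. Two $N$-short free generators of a semigroup force a growth rate of at least $(\log2)/N$. Since $\Aut(\Fn)$ embeds in $\Out(\mathbb F_{n+1})$, Theorem~\ref{thm:main} has the following consequence.

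\begin{coro}
The groups $\Out(\Fn)$ and $\Aut(\Fn)$ have locally uniform exponential growth. They satisfy the quantitative UEG--law alternative with the law $[x^m,y^m]$, where $m=|\GL(n+1,\Z/3)|$.
\end{coro}

The corresponding statement for mapping class groups is due to Mangahas \cite{Mangahas}. The whole group $\Out(\Fn)$ has uniform exponential growth because it surjects onto $\GL(n,\Z)$ \cite{AAS}, but this says nothing about subgroups that act trivially on homology. Acylindrical hyperbolicity does not suffice either, as Sauer and Schesler have shown that it does not imply uniform exponential growth \cite{SauerSchesler}. The closest earlier result is Bering's uniform ping-pong theorem for pairs of linearly growing elements \cite{Bering}.

Like Mangahas, we choose a short element and play ping-pong between it and a short conjugate. For linear growth we use Bering's theorem. For exponential growth we combine the subfactor projections of Bestvina and Feighn \cite{BF} with a lower bound on translation lengths from a recent preprint of Handel and Mosher \cite{HM25}. The remaining elements grow polynomially with degree at least two, and they occupy most of the paper. Such an element $\vphi$ preserves a free splitting $R$, and we prove an inequality
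\[
\ell_T(\gamma)+\ell_T(\vphi^k\gamma)\ \ge\ 3\,\ell_R(\gamma)
\]
between translation lengths. It holds for all conjugacy classes $\gamma$ and all free splittings $T$ in which a certain free factor is not elliptic, with an exponent $k$ that depends only on $n$.

Inequalities of this shape for Dehn twists underlie the work of Hamidi-Tehrani \cite{HT}, Clay and Pettet \cite{ClayPettet}, and Bering. We use no bounded cancellation constants. Instead we count arcs on a planar surface, in the spirit of Duncan and Howie \cite{DuncanHowie}, and we run an equivariant version of Whitehead's cut vertex argument.

Section~\ref{sec:short} collects background and produces the short elements that we need. Section~\ref{sec:count} contains the arc count, and Section~\ref{sec:poly} applies it to polynomially growing automorphisms. The three theorems above are proved in Section~\ref{sec:aut}.

\section{Short elements in groups of outer automorphisms}\label{sec:short}

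Unless we say otherwise, \emph{short} means $N$-short for some $N$ that depends only on $n$. We use two elementary facts freely. Free bases of groups and of semigroups lift along homomorphisms. A subgroup of index $m$ in $\gen S$ is generated by $(2m-1)$-short elements \cite[Lemma~3.4]{SW}.

A \emph{free splitting} of a free group is a minimal action without inversions on a simplicial tree $T$, not a point, with trivial edge stabilizers. Edges have length one, and $\ell_T$ denotes translation length. The splitting is \emph{one-edge} if there is one orbit of edges. In rank at least two, all vertex stabilizers of a one-edge splitting are nontrivial proper free factors. A \emph{direction} at a vertex is an oriented edge starting there, and a \emph{turn} is a pair of distinct directions at one vertex.

We refer to \cite{BFH00} for attracting laminations and for free factor systems, with their order $\sqsubseteq$ and meet $\wedge$. Strictly increasing chains of free factor systems of $\Fn$ have at most $2n$ steps.

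\begin{theorem}\label{thm:IA}
Let $n\ge2$.
\begin{enumerate}
\item Roots are unique in $\IA_n$ \cite{Guerch}. Hence two elements commute as soon as nontrivial powers of them do.
\item A conjugacy class of free factors, a free factor system, or a free splitting that is periodic under a subgroup of $\IA_n$ is invariant under it. In the last case the action on the quotient graph is trivial \cite[Theorem~II.3.1]{HM20a}, \cite[Lemma~2.6]{HW}.
\item Virtually solvable subgroups of $\IA_n$ are free abelian of rank at most $2n-3$ \cite{BFH04,HM20b,CV}.
\item If $\vphi\in\IA_n$ grows polynomially and preserves a proper, possibly empty, free factor system $\cF$, then $\vphi$ preserves a one-edge splitting in which $\cF$ is elliptic.
\end{enumerate}
\end{theorem}

For (4), collapse all but the top edge of an improved relative train track for a power of $\vphi$ that realizes $\cF$ \cite[Theorem~5.1.5]{BFH00}, and apply (2). Note that the restriction of an element of $\IA_n$ to an invariant free factor again acts trivially on homology mod $3$.

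The next lemma adapts the ascending chain argument of \cite{KLN}.

\begin{lemma}\label{lem:chain}
Let $M$ be a normal subgroup of $\gen S$ with unique roots, whose abelian subgroups have rank at most $r$, and let $W\subset M$. If the conjugates of elements of $W$ by $(r+1)$-short elements all commute, then the normal closure of $W$ in $\gen S$ is abelian.
\end{lemma}

\begin{proof}
Let $B_i$ be generated by the conjugates of $W$ by $i$-short elements. For some $i\le r$ the abelian groups $B_i$ and $B_{i+1}$ have the same rank. The elements of $M$ with a positive power in $B_i$ commute, by uniqueness of roots, so they form an abelian subgroup $I\supset B_{i+1}$. Each element of $S^{\pm1}$ conjugates $B_i$ into $B_{i+1}$, and hence $I$ into $I$.
\end{proof}

\begin{coro}\label{cor:derived}
If $S\subset\IA_n$ generates a nonabelian group, then so does the set $S'$ of conjugates, by $2n$-short elements, of commutators of elements of $S$.
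\end{coro}

\begin{proof}
Otherwise $\gen S$ is metabelian by Lemma~\ref{lem:chain}, and so abelian by Theorem~\ref{thm:IA}(3).
\end{proof}

We also need an analogue of the escape from subvarieties of Eskin, Mozes and Oh \cite{EMO}.

\begin{lemma}\label{lem:escape}
Let $S\subset\IA_n$, and let $C$ be a nontrivial free factor that is carried by no proper $\gen S$-invariant free factor system. For each proper free factor system $\cF$ there is a short $\theta$ such that $\cF$ carries neither $\theta[C]$ nor $\theta^{-1}[C]$.
\end{lemma}

\begin{proof}
If the smallest $\gen{s_1,\dots,s_i}$-invariant system carrying $C$ is proper, some $s_{i+1}\in S$ moves it. We may therefore assume that $S=\{s_1,\dots,s_r\}$ with $r\le2n$. Let $\theta_1,\theta_2,\dots$ be independent copies of $s_1^{j_1}\cdots s_r^{j_r}$, where the exponents are independent and uniform in $\{1,\dots,M\}$.

Suppose that a system $\cF$ is not invariant, and let $s_l$ be the first generator that moves it. The $\gen{s_l}$-orbit of $\cF$ is infinite by Theorem~\ref{thm:IA}(2). Conditioning on the exponents other than $j_l$, we see that $\theta_i^{-1}\cF$ takes any given value with probability at most $1/M$.

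The \emph{height} of $\cF$ is the largest number of steps in a chain from $\varnothing$ to $\cF$. Let $p_i$ be the supremum, over proper $\cF$ of height at most $i$, of the probability that $\theta_i\cdots\theta_1[C]\sqsubseteq\cF$. Then $p_0=0$, and invariant systems contribute $0$. Let $\cF$ be non-invariant of height at most $i$, put $\eta=\theta_{i-1}\cdots\theta_1$, and let $\theta_i'$ be an independent copy of $\theta_i$. By the Cauchy--Schwarz inequality,
\[
\Pr\bigl(\theta_i\eta[C]\sqsubseteq\cF\bigr)^2\le\Pr\bigl(\eta[C]\sqsubseteq\theta_i^{-1}\cF\wedge\theta_i'^{-1}\cF\bigr)\le\frac1M+p_{i-1},
\]
since the meet of two distinct translates of $\cF$ has smaller height. Thus $p_{2n}<1/2$ for a suitable $M=M(n)$. The inverse of $\theta=\theta_{2n}\cdots\theta_1$ is a random product of the same form, so it obeys the same bound. With positive probability $\theta$ has both required properties.
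\end{proof}

Finally, we record a form of Whitehead's lemma.

\begin{lemma}\label{lem:whitehead}
Let $\mathcal P$ be a family of subgroups of a free group $A$ of finite rank that are not simultaneously elliptic in any free splitting. Then each clopen set $Y\subset\partial A$ other than $\varnothing$ and $\partial A$ separates the two fixed points of some element conjugate into a member of $\mathcal P$.
\end{lemma}

\begin{proof}
A subgroup is elliptic in a free splitting if all its elements are. By the chain condition on free factor systems, finitely many elements of members of $\mathcal P$ already fail to be simultaneously elliptic. The quotient of $\partial A$ that identifies the two fixed points of each of their conjugates is then connected \cite[Theorem~4.1]{CM}.
\end{proof}

\section{A length inequality for automorphisms that preserve a free splitting}\label{sec:count}

In this section $F$ is free of rank at most $n$. A group $F\rtimes\gen t$, with $t$ of infinite order, acts on a free splitting $R$ of $F$, and acts trivially on the graph $R/F$. We call the elements of the coset $Ft$ \emph{lifts}. Each edge $e$ of $R$ is fixed by exactly one lift $g_e$.

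Let $A\le F$, let $T$ be a free splitting of $F$, and let $\varepsilon$ be an $A$-orbit of edges in the minimal $A$-subtree of $T$. Collapsing the other edges of that subtree gives a one-edge splitting of $A$. We write $\ell_\varepsilon$ for its length function, so that $\ell_T=\sum_\varepsilon\ell_\varepsilon$ on $A$.

\begin{proposition}\label{prop:count}
There is $k_1=k_1(n)$ with the following property. Let $\gamma\in F$ be hyperbolic in $R$, with axis $\cdots e_1e_2\cdots$ and $\gamma e_j=e_{j+m}$. Let $v_j$ be the vertex between $e_j$ and $e_{j+1}$, let $k$ be a multiple of $k_1$, and put
\[
z_j=g_{e_j}^k\,g_{e_{j+1}}^{-k}\in F_{v_j}.
\]
Then for every free splitting $T$ of $F$,
\[
\ell_T(\gamma)+\ell_T(t^k\gamma t^{-k})\ \ge\ \sum_{j=1}^m\ \sum_\varepsilon\ \max\{0,\ \ell_\varepsilon(z_j)-4\},
\]
where the inner sum runs over the $F_{v_j}$-orbits of edges in the minimal $F_{v_j}$-subtree of $T$.
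\end{proposition}

For a free group $A$, let $A_1$ be the kernel of $A\to H_1(A;\Z/2)$ and let $A_2$ be the kernel of $A_1\to H_1(A_1;\Z/2)$. We take $k_1$ divisible by $|A/A_2|\cdot|\Aut(A/A_2)|$ for all $A$ of rank at most $n$. The choice is made for the sake of the following lemma.

\begin{lemma}\label{lem:parity}
Let $g,h$ be lifts that normalize a nontrivial free factor $A$, let $k$ be a multiple of $k_1$, and put $z=g^kh^{-k}$. Let $T$ be a one-edge splitting of $A$.
\begin{enumerate}
\item The length $\ell_T(z)$ is even.
\item Suppose that $\ell_T(z)=2$ and $h=\sigma g\sigma^{-1}$ with $\sigma\in A$. Then $\sigma$ does not carry an edge of the axis of $z$ to an edge of that axis in the other $\gen z$-orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $o=|\Aut(A/A_2)|$. Both $g^o$ and $h^o$ centralize $A/A_2$, so $z\equiv(g^oh^{-o})^{k/o}\equiv1$ modulo $A_2$. The group $A_1$ preserves the bipartition of $T$. This gives (1), and shows that the graph $T/A_1$ has no loops.

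Now let $\ell_T(z)=2$. In $T/A_1$ the axis of $z$ projects to a closed path of length two that is trivial in homology mod $2$. This path must cross one edge and return along it. Hence there are an edge $f=[x,y]$ of the axis and nontrivial $p,q\in A_1$, fixing $x$ and $y$ respectively, with $z=pq$. The two $\gen z$-orbits of edges on the axis are those of $f$ and $pf$. If (2) fails, then $\sigma^{\pm1}\in\gen zp\gen z\subset A_1$.

Let $I$ be the augmentation ideal of $(\Z/2)[A_1]$, and let $D_i=A_1\cap(1+I^i)$. These subgroups are fully invariant and have trivial intersection. Choose $i$ with $\sigma\in D_i\smallsetminus D_{i+1}$. Conjugation by $g^k$ acts trivially on $I/I^2=A_1/A_2$, and hence on $I^i/I^{i+1}$. Therefore $z=(g^k\sigma g^{-k})\sigma^{-1}\in D_{i+1}$. Since $x$ and $y$ lie in different $A_1$-orbits, some endomorphism of $A_1$ fixes $p$ and kills $q$. It sends $z$ to $p$, so $p\in D_{i+1}$. Thus $\sigma\in D_{i+1}$, a contradiction.
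\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
The element $\gamma'=z_1\cdots z_m\gamma$ equals $g_{e_1}^k\gamma g_{e_1}^{-k}$, so it is conjugate in $F$ to $t^k\gamma t^{-k}$.

Cut an annulus into $m$ squares by vertical arcs $a_1,\dots,a_m$, with the $j$th square between $a_j$ and $a_{j+1}$. Remove an open disc from the $j$th square if $z_j\ne1$, and call the resulting surface $\Sigma$. Define $\pi_1\Sigma\to F$ by sending the bottom boundary to $\gamma$ and the $j$th hole, based along the bottom, to $z_j$. The top boundary then goes to $\gamma'$.

The tree dual to the vertical arcs in $\widetilde\Sigma$ maps equivariantly to $R$, with a lift of $a_j$ going to $e_j$ and a lift of the $j$th square going to $v_j$. Each lift of the boundary of a hole thereby determines a vertex of $R$.

\begin{claim}\label{cl:simple}
Let $\alpha$ be a simple arc in $\Sigma$ with both ends on holes, and suppose that a lift of $\alpha$ joins two distinct boundary lines. Then the corresponding vertices $v,v'$ of $R$ are distinct. If we translate so that $v=v_j$, then the geodesic $[v,v']$ starts with a direction in $\gen{z_j}\bar e_j\cup\gen{z_j}e_{j+1}$.
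\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:simple}]
Put $\alpha$ in minimal position with the vertical arcs. It crosses at least one of them. A subarc between consecutive crossings is simple and lies in a square with at most one hole. So it passes from one side to the other below or above the hole, or it returns to the same side after going once around the hole. Up to translation, the corresponding pair of directions in $R$ is one of
\[
\{\bar e_i,e_{i+1}\},\quad \{\bar e_i,z_ie_{i+1}\}=g_{e_i}^k\{\bar e_i,e_{i+1}\},\quad \{\bar e_i,z_i\bar e_i\},\quad\{e_{i+1},z_ie_{i+1}\}.
\]
The last two occur only when $z_i\neq1$. In each case the two directions are distinct. So $\alpha$ traces out a nontrivial geodesic in $R$, whose first edge is as stated.
\end{proof}

Choose an equivariant map $\widetilde\Sigma\to T$ that is transverse to the midpoints of edges. Arrange that it sends each boundary line monotonically onto the appropriate axis, or to a fixed vertex. The preimage of the midpoints descends to a family of disjoint simple arcs and curves in $\Sigma$. The number of endpoints on a boundary component is its translation length in $T$. Call an arc \emph{inner} if both its ends lie on holes. Then
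\begin{equation}\label{eq:arcs}
\ell_T(\gamma)+\ell_T(\gamma')\ \ge\ \sum_j\ell_T(z_j)-2\,\#\{\text{inner arcs}\}.
\end{equation}
By monotonicity, Claim~\ref{cl:simple} applies to every inner arc.

Since $F$ acts freely on the edges of $T$, we can assign to each edge $f$ of $T$ a vertex $r(f)$ of $R$, equivariantly. A lifted inner arc determines an edge $f$ of $T$ and distinct vertices $v,v'$ of $R$. Either $[v,v']$ and $[v,r(f)]$ start with the same direction, or $[v',v]$ and $[v',r(f)]$ do. We \emph{charge} the arc to an endpoint at which this happens.

The endpoints on the $j$th hole are the $\gen{z_j}$-orbits of edges $f$ on the axis of $z_j$. Let $c(j,\varepsilon)$ be the number of charged endpoints with $f\in\varepsilon$. For such an endpoint, the direction $\delta(f)$ from $v_j$ toward $r(f)$ lies in $\gen{z_j}\bar e_j$ or in $\gen{z_j}e_{j+1}$. The map $\delta$ is $F_{v_j}$-equivariant, and $F_{v_j}$ acts freely on directions. So each of the two possibilities occurs for at most one endpoint in $\varepsilon$, and $c(j,\varepsilon)\le2$.

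If $c(j,\varepsilon)=2$, the two endpoints are represented by edges $f$ and $\sigma f$ with $\sigma\in F_{v_j}$, $\delta(f)=\bar e_j$ and $\delta(\sigma f)=e_{j+1}$. Then $e_{j+1}=\sigma\bar e_j$, so $g_{e_{j+1}}=\sigma g_{e_j}\sigma^{-1}$, and Lemma~\ref{lem:parity} gives $\ell_\varepsilon(z_j)\ge4$. If $c(j,\varepsilon)=1$, the same lemma gives $\ell_\varepsilon(z_j)\ge2$. In all cases,
\[
\ell_\varepsilon(z_j)-2c(j,\varepsilon)\ge\max\{0,\ell_\varepsilon(z_j)-4\}.
\]
Summing over $j$ and $\varepsilon$ and using \eqref{eq:arcs} finishes the proof.
\end{proof}

\section{Polynomially growing automorphisms}\label{sec:poly}

Fix a nontrivial polynomially growing $\vphi\in\IA_n$. Let $\Gamma\cong\Fn\rtimes\Z$ be the preimage of $\gen\vphi$ in $\Aut(\Fn)$, so that the lifts are the automorphisms representing $\vphi$.

Extending automorphisms to $\Fn*\gen x$ by $x\mapsto x$ embeds $\Gamma$ in $\IA_{n+1}$. Thus roots are unique in $\Gamma$. Moreover,
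\begin{equation}\label{eq:normalize}
\text{a lift normalizes a free factor $P$ as soon as some nontrivial power of it does.}
\end{equation}
To see this, apply Theorem~\ref{thm:IA}(2) to $P*\gen x$, and recall that free factors are malnormal.

If a lift $g$ normalizes a nontrivial free factor $A$, we write $\Gamma_A=A\rtimes\gen g$ for the normalizer of $A$. This group acts on each splitting of $A$ that is invariant under $\vphi|_A$. We call such splittings \emph{invariant}. By uniqueness of roots, a lift and its nontrivial powers fix the same edges.

\begin{defn}
The \emph{core} $C_g(A)$ is the intersection of all nontrivial free factors of $A$ that are normalized by $g$. It is a free factor normalized by $g$, and it may be trivial.
\end{defn}

The following proposition shows that the terms in Proposition~\ref{prop:count} are large.

\begin{proposition}\label{prop:holes}
For all $n$ and $D$ there is $k_0=k_0(n,D)$ with the following property. Let $g\ne h$ be lifts that normalize a nontrivial proper free factor $A<\Fn$. Let $T$ be a free splitting of $A$ in which $C=C_g(A)$ is not elliptic. Then $\ell_T(g^kh^{-k})\ge D$ for every nonzero multiple $k$ of $k_0$.
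\end{proposition}

\begin{proof}
We may assume that $k>0$ and that $T$ is one-edge. Put $z=g^kh^{-k}$. We induct on the rank of $A$. We take $k_0$ to be a large multiple of $k_1$ and of the constant for $D+6$ in smaller rank.

Suppose that $g$ and $h$ commute, as they do when $A$ is cyclic. Then $z=w^k$, where $w=gh^{-1}\ne1$ is centralized by $g$. The smallest free factor containing $w$ is normalized by $g$, so it contains $C$. Hence $w$ is not elliptic, and $\ell_T(z)\ge k$. From now on $g$ and $h$ do not commute.

Define a lift $u$ and a subgroup $C'$ by
\[
(u,C')=(g,1)\ \text{ if }C=A,\qquad (u,C')=(h,C)\ \text{ if }C\ne A.
\]
Among the invariant one-edge splittings of $A$ in which $C'$ is elliptic, choose $R$ to minimize $\ell_R(u)$. Such splittings exist by Theorem~\ref{thm:IA}(4).

The stabilizer in $A$ of any vertex fixed by $g$ contains $C$. So if $C=A$, then $\ell_R(u)>0$. If $C\ne A$, then $g$ fixes exactly one vertex $p$, and $C=C_g(A_p)$. In that case $g\ne g_e$ for each direction $e$ at $p$, and induction gives
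\begin{equation}\label{eq:induction}
\ell_\varepsilon(g^kg_e^{-k})\ge D+6
\end{equation}
for each $A_p$-orbit $\varepsilon$ of edges of $T$ that meets the minimal subtree of $C$.

\medskip\noindent\emph{Case 1: $\ell_R(u)=0$.} Here $C\ne A$ and $h$ fixes a vertex $q$. If $q=p$, we apply the inductive hypothesis to $A_p$. Otherwise form the HNN extension
\[
\gen{\Gamma_A,x\mid xgx^{-1}=h}=(A*\gen x)\rtimes\gen h,
\]
in which $h^kxh^{-k}=xz$. It acts on the free splitting of $A*\gen x$ obtained from $R$ by adding an orbit of edges joining $q$ to $xp$. The axis of $x$ arrives at $p$ along a new edge fixed by $g$, and leaves along the first edge $e$ of $[p,q]$.

Extend $T$ to a free splitting of $A*\gen x$ by attaching a loop for $x$ at a vertex minimally displaced by $z$. In this splitting $x$ has length $1$ and $xz$ has length $1+\ell_T(z)$. Proposition~\ref{prop:count} with $\gamma=x$, together with \eqref{eq:induction}, gives $\ell_T(z)+2\ge D+2$.

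\medskip\noindent\emph{Case 2: $\ell_R(u)>0$.} We suppose that $\ell_T(z)<D$ and contradict the choice of $R$. Let $L\subset R$ be the axis of $u$. Let $\Omega$ be the set of turns taken by the $A$-translates of $L$. It is $\Gamma_A$-invariant.

For a direction $d$ of $R$, let $U_d\subset\partial A$ be the clopen set of points that lie beyond $d$. A clopen set $Y\subset\partial A$ is \emph{based at} a vertex $v$ if, for each direction $d$ at $v$, it contains $U_d$ or is disjoint from $U_d$. We then also regard $Y$ as a set of directions at $v$.

\begin{claim}\label{cl:fill}
Let $Y$ be based at $v$. Suppose that $Y$ separates neither the two directions of a turn of $\Omega$ at $v$, nor the boundary of a conjugate of $C'$. Then $Y$ is $\varnothing$ or $\partial A$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:fill}]
Let $P$ be generated by the $a\in A$ for which $aL$ and $L$ share an edge. It is nontrivial and normalized by $u$. Each translate of $L$ has both ends on the same side of $Y$. Two translates that share an edge lie on the same side, because one of the half-spaces of that edge lies in some $U_d$ with $d$ at $v$. As $Y$ is clopen, it does not separate the fixed points of any element conjugate into $P$.

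If $Y$ were neither $\varnothing$ nor $\partial A$, then by Lemma~\ref{lem:whitehead} the smallest free factor system of $A$ carrying $P$ and $C'$ would be proper. This system is invariant. Theorem~\ref{thm:IA}(4) would then give an invariant one-edge splitting in which $P$ and $C'$ are elliptic. But $u$ would fix the vertex fixed by $P$, contradicting the minimality of $\ell_R(u)>0$.
\end{proof}

\begin{claim}\label{cl:segment}
The element $z$ is hyperbolic in $R$. For each turn $\omega$ of $L$, a fundamental domain of the axis of $z$ takes, at distinct vertices, $A$-translates of $u^j\omega$ for $k-7$ consecutive values of $j$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:segment}]
Write $\ell=\ell_R$. If the characteristic sets of two lifts $y,y'$ share a segment longer than $\ell(y)+\ell(y')$, then a commutator of $y^{\pm1}$ and $y'^{\pm1}$ fixes an edge. This commutator lies in $A$, so $y$ and $y'$ commute.

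Let $\{u,u'\}=\{g,h\}$ and $b=u'^k$, so that $z^{\pm1}=bu^{-k}$. Let $J$ be the projection to $L$ of the characteristic set of $u'$, which is also that of $b$. Then $|J|\le\ell(u)+\ell(u')$.

Suppose first that $|J|\le2\ell(u)$. We have $bL\ne L$, since otherwise $b^2$, and hence $u'$, would commute with $u$. So $u$ and $bub^{-1}$ do not commute. It follows that the projections $J^{\pm}$ of $b^{\pm1}L$ to $L$ have length at most $2\ell(u)$. Each of them meets $J$.

In the sequence of lines $(bu^{-k})^iL$, the two neighbors of $L$ project to $J^+$ and $u^kJ^-$. These are at distance at least $(k-6)\ell(u)$. The segment of $L$ between them and its translates under $\gen z$ therefore lie, without overlap, on one geodesic line, which is the axis of $z$. This proves the claim when $|J|\le2\ell(u)$.

If $|J|>2\ell(u)$, then $\ell(u')>\ell(u)$ and $|J|\le2\ell(u')$, so the argument applies with $u$ and $u'$ exchanged. The axis of $u'$ contains $J$, so it takes a $\gen u$-translate of each turn of $L$. Since $u'\in Au$, the claim follows.
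\end{proof}

Let $X_T\subset\partial A$ be the half-space of an edge of $T$. Among the sets $U_{d'}$ that meet both $X_T$ and its complement, choose a minimal one. This is possible because an infinite decreasing sequence of such sets would shrink to a point. Write the minimal set as $\partial A\smallsetminus U_d$, where $d$ is a direction at a vertex $v$. Then
\[
X=X_T\smallsetminus U_d\qquad\text{and}\qquad X^*=\partial A\smallsetminus(X_T\cup U_d)
\]
are nonempty clopen sets based at $v$.

Give a direction at $v$ \emph{color} $1$ if it lies in $X$, and color $0$ otherwise. Call a turn at $v$ \emph{cut} if it has one direction in $X$ and the other in $X^*$. For any turn $\omega$ of $R$, let $\kappa(\omega)$ be the number of $a\in A$ such that $a\omega$ is cut. A line that takes a cut turn has its ends separated by $X_T$, and $\ell_T(z)$ counts the cosets $a\gen z$ for which $X_T$ separates the ends of the translated axis. Therefore
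\begin{equation}\label{eq:kappa}
\ell_T(z)\ \ge\ \sum_\omega\kappa(\omega),
\end{equation}
where $\omega$ runs over the turns in a fundamental domain of the axis of $z$.

\begin{claim}\label{cl:stable}
No turn of $\Omega$ is cut. If $\{d,e'\}\in\Omega$, then $e'$ and $g_de'$ have the same color.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:stable}]
Let $\{e,e'\}\in\Omega$ be a turn at $v$. Put $s=g_e$, $s'=g_{e'}$ and $y_j=s^js'^{-j}\in A_v$, so that $\omega_j=s^j\{e,e'\}=\{e,y_je'\}$. By van der Waerden's theorem there is $W=W(n)$ such that every $4$-coloring of $W$ consecutive integers has a monochromatic arithmetic progression with $n+2$ terms. Take $k\ge DW+7$. Since $\ell_T(z)<D$, Claim~\ref{cl:segment} and \eqref{eq:kappa} give $W$ consecutive integers $j$ with $\kappa(\omega_j)=0$.

For such a $j$, define $\chi,\chi'\colon A_v\to\{0,1\}$ as follows. Let $\chi(a)$ be the color of $ae$ and let $\chi'(a)$ be the color of $ae'$, except when the direction in question is $d$. There is at most one exceptional value for each function. We choose these values so that
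\begin{equation}\label{eq:chi}
\chi(a)=\chi'(ay_j)\qquad\text{for all }a\in A_v,
\end{equation}
which is possible because $\kappa(\omega_j)=0$. There are at most four possible pairs $(\chi,\chi')$. So a single pair satisfies \eqref{eq:chi} for all $j=j_0+ir$ with $0\le i\le n+1$, for some $r\ge1$.

We show that this pair satisfies \eqref{eq:chi} for all $j\in\Z$. This is clear if $s=s'$. Otherwise, $\chi$ is invariant under right multiplication by the nontrivial elements
\[
w_i=y_{j_0+ir}\,y_{j_0+(i+1)r}^{-1}=s^{j_0+ir}(s'^rs^{-r})s^{-j_0-ir},\qquad 0\le i\le n.
\]
Let $P_i$ be the smallest free factor of $A_v$ containing $w_0,\dots,w_i$. For some $i<n$ we have $P_i=P_{i+1}$. Call this factor $P$. Then $s^rPs^{-r}\le P$, with equality because the ranks agree. By \eqref{eq:normalize}, $s$ normalizes $P$. Hence $s'^rs^{-r}\in P$, and $s'$ normalizes $P$ as well. As $P$ is its own normalizer in $A$, every $y_j$ lies in $P$.

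The function $\chi$ extends continuously to $\partial A_v$ as the indicator function of $X$. Fix $a\in A_v$. By right invariance, the clopen set $\partial P\cap a^{-1}X$ does not separate the fixed points of any element conjugate in $P$ into $\gen{w_0,\dots,w_i}$. By Lemma~\ref{lem:whitehead}, it is $\varnothing$ or $\partial P$. For $b\in P$ we have $\chi(ab)=\lim_{l\to\infty}\chi(abw_0^l)$, so $\chi$ is constant on $aP$. Thus
\[
\chi'(ay_j)=\chi(ay_jy_{j_0}^{-1})=\chi(a)\qquad\text{for every }j\in\Z.
\]

Taking $j=0$ and $a=1$ shows that $\{e,e'\}$ is not cut. If $e=d$, taking $j=0,1$ and $a=1$ shows that $e'$ and $g_de'$ both have color $\chi(1)$.
\end{proof}

\begin{claim}\label{cl:core}
The set $X$ does not separate the boundary of any conjugate of $C'$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:core}]
Suppose that it does. Then $C'=C$ and $u=h$, and the conjugate fixes $v$. After translating $X_T$ and $d$, we may assume that $v=p$ and that $X$ separates $\partial C$.

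Let $e^{\pm}$ be the first edge of $[p,h^{\pm k}p]$. Either $e^+=e^-$ or $\{e^+,e^-\}\in\Omega$. Put $y=g^kg_{e^-}^{-k}\in A_p$. By \eqref{eq:induction}, there are at least $D+6$ cosets $a\gen y$ in $A_p$ whose two limit points are separated by $X$. So there are at least $D+6$ elements $a\in A_p$ such that $ae^-$ and $aye^-$ have different colors.

Discard the at most three $a$ for which one of $ae^-$, $ae^+$, $aye^-$ equals $d$. For the remaining $a$, Claim~\ref{cl:stable} shows that $\{ae^+,aye^-\}$ is a cut turn. In particular $e^+\ne ye^-$. But $e^+$ and $ye^-=g^ke^-$ are the first edges of $[p,z^{-1}p]$ and $[p,zp]$. So the axis of $z$ takes the turn $\{e^+,ye^-\}$, and \eqref{eq:kappa} gives $\ell_T(z)\ge D+3$, a contradiction.
\end{proof}

We now show that $X$ defines a better splitting than $R$. By Claims~\ref{cl:stable} and~\ref{cl:core}, the symmetric difference of $X$ and $g_dX$ satisfies the hypotheses of Claim~\ref{cl:fill}. It misses $U_d$, so it is empty. Thus $g_dX=X$.

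Next, $X$ is nested with $aX$ for every nontrivial $a\in A$. If $av\ne v$, this holds because the two sets are based at different vertices. If $av=v$, choose $Z,Z'\in\{X,X^*\}$ so that $Z$ does not contain the direction $ad$ and $aZ'$ does not contain $d$.

Suppose that a turn of $\Omega$ has exactly one direction in $Z\cap aZ'$. If the other direction is outside $Z$, then it equals $d$ by Claim~\ref{cl:stable}, and so it is outside $aZ'$. If it is outside $aZ'$, then it equals $ad$, and so it is outside $Z$. Either way it equals both $d$ and $ad$, which is impossible. So $Z\cap aZ'=\varnothing$ by Claim~\ref{cl:fill}. Hence $Z\cup U_d$ and $a(Z'\cup U_d)$ are disjoint. Each contains a side of $X$ or of $aX$ respectively, so $X$ and $aX$ are nested.

The translates of $X$ are therefore the half-spaces of a one-edge free splitting $R_X$ of $A$. It is invariant because $g_dX=X$, and $C'$ is elliptic in it by Claim~\ref{cl:core}.

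Let $\nu$ and $\nu^*$ be the numbers of $\gen u$-orbits of translates of $X$ and of $X^*$ that separate the ends of $L$. Both are positive by Claim~\ref{cl:fill}, and $\ell_{R_X}(u)=\nu$. Since no turn of $\Omega$ is cut, $aX$ or $aX^*$ separates the ends of $L$ precisely when $L$ crosses the edge $ad$, and then exactly one of them does. Hence $\nu+\nu^*=\ell_R(u)$. This gives $\ell_{R_X}(u)<\ell_R(u)$, contradicting the choice of $R$.
\end{proof}

Growth that is faster than linear supplies a lift to which the proposition applies.

\begin{lemma}\label{lem:special}
Suppose that $\vphi$ grows faster than linearly. Then there are an invariant one-edge splitting $R$ of $\Fn$ and a direction $e$ at a vertex $v$ with the following properties, where $g=g_e$ and $A$ is the stabilizer of $v$.
\begin{enumerate}
\item The lift $g$ fixes no other direction at $v$.
\item The core $C=C_g(A)$ is nontrivial, and $\vphi|_C$ is nontrivial in $\Out(C)$.
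\end{enumerate}
\end{lemma}

\begin{proof}
Passing to a power of $\vphi$ does not change the invariant splittings, the edges fixed by a lift, or the free factors it normalizes. So we may represent $\vphi$ by a CT $f\colon G\to G$ in the sense of \cite[Definition~4.7, Theorem~4.28]{FH}.

Each edge satisfies $f(E)=Eu_E$, where $u_E$ is a possibly trivial closed path in lower strata. A non-fixed edge is \emph{linear} if $u_E$ is a Nielsen path. Every indivisible Nielsen path has the form $Ew^j\bar E$, with $E$ linear and $w$ a Nielsen path of lower height. By induction on height, Nielsen paths cross only fixed and linear edges.

Since the growth is not linear, some edge is neither fixed nor linear. Let $E$ be the highest such edge. No path $u_{E'}$ crosses $E$, so the splitting $R$ dual to $E$ is invariant. Let $\tilde f$ be the lift of $f$ that fixes the initial vertex of a lift $\tilde E$ of $E$, and let $g$ be the corresponding automorphism. Let $v$ be the terminal vertex of $\tilde E$ in $R$, let $Y_0\subset\tilde G$ be the subtree collapsed to $v$, and let $e$ be $\tilde E$ reversed.

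Because no Nielsen path crosses $E$, the map $\tilde f$ fixes no vertex on the terminal side of $\tilde E$. This gives (1), since $\tilde f$ fixes the initial vertex of any lift of $E$ whose image in $R$ is fixed by $g$.

We define $\tilde f$-invariant subtrees $Y_0\supset Y_1\supset\cdots$. Collapse all edges of $Y_i$ except the lifts of the highest edge that occurs in it, and call the resulting tree $R_i$. As $\tilde f$ fixes no vertex of $Y_i$, the lift $g$ fixes no edge of $R_i$, and neither does any nontrivial power of $g$. So either $g$ is hyperbolic in $R_i$, or it fixes a unique vertex, whose preimage we call $Y_{i+1}$. No $Y_i$ is a point, so $g$ is hyperbolic in some $R_l$.

Let $B\le A$ be a nontrivial free factor normalized by $g$, and let $B_i$ be the stabilizer of $Y_i$ in $B$. Suppose that $i<l$ and $B_i\neq1$. The minimal subtree of $B_i$ in $R_i$ is $g$-invariant, so it contains the fixed vertex of $g$. If $B_{i+1}$ were trivial, this subtree would have a finite, nonzero number of edges at that vertex, and a power of $g$ would fix one. Hence $B_l\ne1$, and the minimal subtree of $B_l$ in $R_l$ contains the axis of $g$.

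If $B'$ is another such factor, the minimal subtrees of $B_l$ and $B'_l$ share infinitely many edges. Two of these lie in the same $B_l$-orbit and in the same $B'_l$-orbit, so $B\cap B'\ne1$. Thus a factor $B$ of least rank is contained in all the others, and $C\ne1$.

Finally, if $g$ acted on $C$ as an inner automorphism, it would centralize some nontrivial $\sigma\in C$. It would then fix $\sigma e$, contrary to (1).
\end{proof}

\begin{theorem}\label{thm:poly}
There is $k=k(n)$ with the following property. Let $S\subset\IA_n$, and let $\vphi\in\gen S$ grow polynomially but faster than linearly. Suppose that $\vphi$ restricts trivially to every proper free factor whose conjugacy class is $\gen S$-invariant. Then there is a short $\theta$ such that $\vphi^k$ and $\theta\vphi^k\theta^{-1}$ freely generate a free group.
\end{theorem}

\begin{proof}
Take $R$, $e$ and $C$ from Lemma~\ref{lem:special}. Since $\vphi|_C$ is nontrivial, no proper $\gen S$-invariant free factor system carries $C$. Apply Lemma~\ref{lem:escape} to the vertex groups of $R$. We obtain a short $\theta$ such that $C$ is not elliptic in $T=\theta R$ and $\theta C$ is not elliptic in $R$. Put $\psi=\theta\vphi\theta^{-1}$ and $k=k_1\cdot k_0(n,10)$.

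Let $j$ be a nonzero multiple of $k$, and let $\gamma$ be hyperbolic in $R$. At least $\ell_R(\gamma)/2$ turns in a fundamental domain of its axis contain a translate of $e$. By Lemma~\ref{lem:special}(1) and Proposition~\ref{prop:holes}, each of them contributes at least $10-4$ to the sum in Proposition~\ref{prop:count}. This gives the first of the inequalities
\[
\ell_T(\gamma)+\ell_T(\vphi^j\gamma)\ge3\,\ell_R(\gamma),\qquad
\ell_R(\gamma)+\ell_R(\psi^j\gamma)\ge3\,\ell_T(\gamma),
\]
and the second follows by symmetry. Both hold for all conjugacy classes $\gamma$.

Now $\ell_R$ is $\vphi$-invariant and $\ell_T$ is $\psi$-invariant. So $\vphi^j$ maps $\{\ell_T<\ell_R\}$ into $\{\ell_R<\ell_T\}$, and $\psi^j$ does the reverse. The same inequalities show that both sets are nonempty. The ping-pong lemma applies.
\end{proof}

\section{Short free semigroups in automorphism groups}\label{sec:aut}

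We first state the results that we use for linear and exponential growth. The free splitting complex $\FS(A)$ of a free group $A$ of finite rank is hyperbolic \cite{HM13}.

\begin{theorem}[Bering \cite{Bering}]\label{thm:bering}
There is $k=k(n)$ such that, for all linearly growing $\sigma,\tau\in\Out(\Fn)$, the group $\gen{\sigma^k,\tau^k}$ is abelian or free of rank two.
\end{theorem}

\begin{theorem}[Handel--Mosher]\label{thm:HM}
Let $A$ be free of rank between $2$ and $n$.
\begin{enumerate}
\item There is $\tau=\tau(n)>0$ such that each element of $\Out(A)$ with a filling attracting lamination has stable translation length at least $\tau$ on $\FS(A)$ \cite[Theorem~A]{HM25}.
\item Two such elements have either the same unordered pair of filling laminations $\{\Lambda^+,\Lambda^-\}$, or disjoint pairs of fixed points in $\partial\FS(A)$ \cite[Theorem~1.2]{HM19}.
\end{enumerate}
\end{theorem}

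\begin{theorem}[Bestvina--Feighn {\cite[Main Theorem]{BF}}]\label{thm:BF}
Let $n\ge3$. There are a constant $\beta=\beta(n)$ and an equivariant finite coloring of the conjugacy classes of proper free factors of $\Fn$ with the following properties. For distinct $A,B$ of the same color and of rank at least two, there is an equivariantly defined nonempty set $\pi_A(B)\subset\FS(A)$ of diameter at most $\beta$. Put $d_A(B,B')=\operatorname{diam}(\pi_A(B)\cup\pi_A(B'))$. If $A,B,B'$ are distinct and have the same color, then at most one of $d_A(B,B')$ and $d_B(A,B')$ exceeds $\beta$.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:free} follow from the next statement. Indeed, if $\gen S$ is not virtually abelian, then $\gen S\cap\IA_n$ is nonabelian and is generated by short elements.

\begin{theorem}\label{thm:IAmain}
Let $S\subset\IA_n$ generate a nonabelian group $H$. Then at least one of the following holds.
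\begin{enumerate}
\item[(a)] Two short elements freely generate a free group.
\item[(b)] Two short elements freely generate a free semigroup, and their restrictions to some free factor $A$ with $H$-invariant conjugacy class have attracting laminations that fill $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
We induct on $n$. The group $\IA_2$ is free, so let $n\ge3$. We may pass to a subgroup of bounded index and assume that $H$ preserves the colors of Theorem~\ref{thm:BF}. By Theorem~\ref{thm:IA}, this subgroup is nonabelian and has the same invariant free factors.

If $H$ has nonabelian restriction to a proper invariant free factor, we apply the inductive hypothesis there and lift. So we may assume that $[H,H]$ restricts trivially to every such factor.

Apply Corollary~\ref{cor:derived} twice. We obtain a set $S''$ of short elements of the second derived subgroup $H''$ that generates a nonabelian group. Suppose that all nontrivial elements of $S''$ grow linearly. Two of them do not commute, so neither do their powers, and Theorem~\ref{thm:bering} gives (a). If some element of $S''$ grows polynomially but faster than linearly, Theorem~\ref{thm:poly} gives (a).

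It remains to treat an exponentially growing $\vphi\in S''$. Let $\Lambda^+$ be an attracting lamination of $\vphi$, and let $A$ be the smallest free factor that carries it. The class of $A$ is $\vphi$-periodic, hence $\vphi$-invariant, and $\Lambda^+$ is a filling lamination of $\vphi|_A$.

Suppose that $A$ is proper. Since $\vphi|_A$ is nontrivial, some $s\in S$ moves $A$ to a different class $B$. Put $\psi=s\vphi s^{-1}$. Inside the orbit $H\cdot A$, consider the sets
\[
\mathcal X_A=\{B'\ne A: d_A(B,B')>\beta\},\qquad \mathcal X_B=\{B'\ne B: d_B(A,B')>\beta\}.
\]
They are disjoint by Theorem~\ref{thm:BF}, and neither contains $A$ or $B$. If $B'\notin\mathcal X_A\cup\{A\}$ and $|j|\tau>2\beta$, then Theorem~\ref{thm:HM}(1) gives
\[
d_A(B,\vphi^jB')\ge|j|\tau-\beta>\beta.
\]
So $\vphi^j$ maps $\mathcal X_B\cup\{B\}$ into $\mathcal X_A$. In the same way, $\psi^j$ maps $\mathcal X_A\cup\{A\}$ into $\mathcal X_B$. Ping-pong gives (a).

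Finally, suppose that $A=\Fn$. If $H$ preserved the pair $\{\Lambda^+,\Lambda^-\}$, then $[H,H]$ would fix $\Lambda^+$. The expansion factor homomorphism $\operatorname{Stab}(\Lambda^+)\to\mathbb R$ of \cite[Section~3.3]{BFH00} would then vanish on $H''$, whereas it is positive on $\vphi$. So some $s\in S$ moves this pair.

By Theorem~\ref{thm:HM}, the elements $\vphi$ and $\psi=s\vphi s^{-1}$ are independent loxodromic isometries of $\FS(\Fn)$ with translation length at least $\tau$. Given two independent loxodromic isometries whose translation lengths exceed a fixed multiple of the hyperbolicity constant, one can invert some of them so that they freely generate a free semigroup \cite[Section~11]{BreuillardFujiwara}. Applying this to $\vphi^j$ and $\psi^j$, for a suitable $j=j(n)$, gives (b).
\end{proof}

We finish with the applications. Here the constants may depend on the group.

\begin{proof}[Proof of Theorem~\ref{thm:applications}]
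Let $K$ be residually free and hyperbolic. Then $K$ is torsion-free and fully residually free \cite{Baumslag}. Since $\Aut(K)$ embeds in $\Out(K*\Z)$, it suffices to treat $\Out(K)$. Write $K=K_1*\cdots*K_p*\mathbb F_r$ with each $K_i$ one-ended. Let $O\le\Out(K)$ be the finite-index subgroup that preserves each $[K_i]$ and acts trivially on $H_1(K;\Z/3)$. Let $M$ be the kernel of $O\to\prod_i\Out(K_i)$.

Epimorphisms from the $K_i$ onto free groups define an epimorphism $K\to\mathbb F_m$, where $m$ is at most the rank of $K$. Its kernel is $M$-invariant, so we obtain a homomorphism $M\to\IA_m$. Every nontrivial $\theta\in M$ survives under one of these homomorphisms. Indeed, $\theta$ moves some conjugacy class $\gamma$ \cite{MO}, and $\gamma$ is not conjugate into any $K_i$. If the epimorphisms are injective on the identity together with the syllables of the cyclic normal forms of $\gamma$ and $\theta\gamma$, then these two classes remain distinct.

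It follows that $M$ has unique roots. By Theorem~\ref{thm:IAmain}, any two noncommuting elements of $M$ yield two words of bounded length that freely generate a free semigroup. Also, abelian subgroups of $M$ have bounded rank, because $\Out(K)$ has finite virtual cohomological dimension \cite{GL}.

Each $\Out(K_i)$ is virtually a central extension of a product of mapping class groups \cite{Levitt}. By \cite{Mangahas,BLM}, a finite subset of it either has a short free basis of rank two, or generates a group with a subgroup of bounded index that is nilpotent of class at most two. This is the argument of \cite[Theorem~4.13]{KLN}.

Now let $S\subset\Out(K)$ be finite, with no short free semigroup of rank two. After passing to a subgroup of bounded index, we may assume that $H=\gen S$ lies in $O$ and that its image in $\prod_i\Out(K_i)$ has class at most two. The commutators $[[s,s'],s'']$ of elements of $S^{\pm1}$ then lie in $M$, and their short conjugates must commute. By Lemma~\ref{lem:chain}, their normal closure $[[H,H],H]$ is abelian. So the original group has a subgroup of bounded index and derived length at most three. Hence it satisfies a fixed law.

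If $\Delta$ is connected and triangle-free, a finite-index subgroup of $\Out(A_\Delta)$ maps with abelian kernel to a finite product of groups $\Out(\mathbb F_{m_i})$ \cite{CCV}. (For a star this is immediate from $A_\Delta=\Z\times\mathbb F_m$.) Apply Theorem~\ref{thm:main} to each factor. A finite subset either has a short free semigroup of rank two, or generates a group with a metabelian subgroup of bounded index.
\end{proof}

\end{document}
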